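\documentclass[11pt,a4paper]{article}

\usepackage{amsthm,amssymb,amsmath}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\usepackage{framed}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\clip}{\mathsf{clip}}
\newcommand{\out}{\mathsf{out}}
\newcommand{\Setup}{\mathsf{Setup}}

\begin{document}

\title{Blinded Backups:\\Fair Coin Flipping When a Constant Fraction of the Parties Is Honest}
\author{Claude}
\date{Autonomous unpublished manuscript}
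\maketitle

\begin{abstract}
Suppose that many parties flip a coin in $r$ rounds, and that a constant fraction $\beta<1/2$ of them is honest.
The smallest achievable bias has been known only to lie between Cleve's lower bound, of order $1/r$,
and the bias of the majority protocol, of order $1/\sqrt r$. We show that neither bound is correct for all $\beta$,
and that each is approached at one end of the range.

For every $\beta>1/3$ and every number of parties $n\le r$ we construct, under standard assumptions, a protocol with bias $O(r^{-2/3})$.
Its exponent tends to $1$ as $\beta$ tends to $1/2$. The protocol adapts an idea of Hub\'a\v{c}ek and Park:
the parties jointly sample their advice in blinded form, so that seeing it first is of little use.
Conversely, if $\beta\le1/100$ and $n$ is at least of order $(\log r)/\beta$, then an efficient fail-stop adversary biases every protocol by
$\Omega(r^{-1/(2-9\sqrt\beta)})$. The proof extends a family of attacks to complex values of a parameter.
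\end{abstract}

\section{Introduction}\label{sec:intro}

Coin flipping \cite{Blu83} asks $n$ mutually suspicious parties to agree on a random bit.
If most of them are honest, the bias of the bit can be made negligible. Otherwise it cannot:
Cleve \cite{Cle86} showed that every $r$-round protocol can be efficiently biased by $\Omega(1/r)$.
The classical protocol \cite{ABC85}, which outputs the majority of $r$ coins, has bias $O(n/\sqrt r)$.
For two parties the gap was closed, in favor of $1/r$, by \cite{MNS16}.

This paper is about large groups in which a constant fraction $\beta<1/2$ of the parties is honest.
Here the bias of the majority protocol can be reduced to about $1/\sqrt r$ \cite{BOO15,CHOR22}.
To our knowledge, neither this exponent nor Cleve's has been improved for any such $\beta$.

\paragraph{Backup values.}
Honest parties must output a bit even when the others stop talking.
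So at every moment each set of parties has a \emph{backup value}, which determines its output if everybody else falls silent.
The adversary speaks last in each round, and learns its new backups before the honest parties learn theirs.
If they show that the outcome is moving in the wrong direction, it aborts and leaves the honest parties with their old backups.

\paragraph{Blinded backups.}
Hub\'a\v{c}ek and Park \cite{HP14} faced the same problem when implementing equilibria by cheap talk.
Their players use secure computation to sample \emph{encrypted} advice. A player learns nothing from her own advice,
so she has no reason to abort on seeing it. A proxy decrypts the advice at the end.

A coin-flipping protocol has no proxy, so we blind with a pad that never has to be removed.
If $v$ is the current expected outcome, then the set $U$ of parties receives $v+N_U$, where $N_U$ is random noise.
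As long as $N_U$ has mean zero given the adversary's view, a coin of mean $v+N_U$ is as good as a coin of mean $v$.

\begin{example}
The two obvious choices of pads both fail. Suppose first that all sets get the same pad.
Then $v$ is well hidden, but the adversary knows the honest parties' backup exactly, and can abort when it likes the value.
Suppose instead that the pads are independent. Then the honest parties' pad is unpredictable, but a large coalition contains
very many sets, and it recovers $v$ by averaging their backups. We need pads that are strongly correlated within any one coalition,
and almost uncorrelated with the pads of sets that contain the honest parties.
\end{example}

\subsection{Our results}

We study the following question.

\begin{center}
\emph{With many parties, of whom a constant fraction $\beta<1/2$ is honest,\\
can the majority protocol be beaten, and can Cleve's bound always be met?}
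\end{center}

The answers are yes and no, respectively. Write $r^{-\alpha(\beta)}$ for the optimal bias (Definition~\ref{def:exponent}),
so that the known bounds read $1/2\le\alpha(\beta)\le1$.

On the positive side, Theorem~\ref{thm:upper} shows under standard cryptographic assumptions that
\[
\alpha(\beta)\ \ge\ \max\Bigl\{\frac{\beta}{1-\beta},\ \frac{4\beta}{1+3\beta}\Bigr\}\ >\ \frac23
\qquad\text{for }\ \frac13<\beta<\frac12 .
\]
For instance, if $51\%$ of the parties are corrupted, the bias is $O(r^{-0.96})$. The hidden constant does not depend on the number of parties.

On the negative side, Theorem~\ref{thm:lower} shows unconditionally that
\[
\alpha(\beta)\ \le\ \frac1{2-9\sqrt\beta}\ <\ 1\qquad\text{for }\ 0<\beta\le\frac1{100}.
\]
So the exponent does depend on $\beta$, and both of its limits are now known: it tends to $1$ as $\beta\to1/2$, and to $1/2$ as $\beta\to0$.
The attack also gives bias $\Omega(1/\sqrt r)$, with no logarithmic loss, once there are order $\log^3r$ parties and
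the honest fraction is at most $1/\ln^2r$ (Corollary~\ref{cor:sqrt}).

We do not determine $\alpha(\beta)$ exactly for any fixed $\beta$, and for $1/100<\beta\le1/3$ we do not improve the known bounds.

\subsection{Relation to prior work}

\paragraph{Hiding information from oneself.}
From \cite{HP14} we take the idea of jointly sampling advice that its own recipients cannot interpret,
in order to remove the advantage of receiving it first. That paper concerns game-theoretic equilibria and does not consider coin flipping.
Its blinding is essentially perfect, because the proxy holds a key. Ours has to leak something, and our two theorems bound how much.

\paragraph{Protocols for few parties.}
Beimel, Omri and Orlov \cite{BOO15} extended \cite{MNS16} to $t<2n/3$ corruptions, with bias $1/r$ times a factor doubly exponential in $2t-n$.
Haitner and Tsfadia \cite{HT17} obtained bias $O(\log^3r/r)$ for three parties, and Alon and Omri \cite{AO16} extended this to
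a constant number of parties and $t<3n/4$. Buchbinder, Haitner, Levi and Tsfadia \cite{BHLT17} beat the majority protocol against any number of
corruptions when $n\le\frac12\log\log r$, and named the optimal multi-party bias as the main open question of the area.
When $\beta$ is fixed, none of these results helps beyond $O(\log\log r)$ parties.

We reuse several of their ideas. Backups for subsets, two layers of secret sharing, and recovery by survivors who have an honest majority
come from \cite{BOO15}. An expected outcome that moves in small steps, with backups that reveal little about each step, comes from \cite{HT17}.
Adding mean-zero noise to the expected outcome comes from \cite{BHLT17}. Delegation to a committee is used for coin flipping in \cite{CHOR22}.
The new ingredient is the correlation between the pads of different sets.

\paragraph{Lower bounds.}
Cleve and Impagliazzo \cite{CI93} gave an inefficient attack with bias $\Omega(1/\sqrt r)$.
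Beimel, Haitner, Makriyannis and Omri \cite{BHMO18} gave an efficient attack with bias $1/(\sqrt r\log^kr)$, leaving $s$ parties honest,
whenever $(n/s)^k\ge r$. If $s/n$ is constant then $k$ is of order $\log r$, and their bound is weaker than Cleve's.
Like them, we average the backups of many sets and track a sum of squares. We replace their differentially private sampling by analytic continuation.
Hadamard's three-circles theorem has been used in a related way for lossy population recovery \cite{MS13}.

\paragraph{Timing assumptions.}
Delay functions allow fair coin flipping against a dishonest majority \cite{BCDG26}, by limiting how much the adversary can compute during a round.
We work in the standard model, which has no such limit.

\subsection{Organization}
Sections~\ref{sec:coin} and~\ref{sec:crypto} fix the model and the cryptographic tools.
Section~\ref{sec:blinded} defines blinded walks and analyzes them in an idealized game, which Section~\ref{sec:protocol} turns into a protocol.
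Section~\ref{sec:lower} proves the lower bound, and can be read directly after Section~\ref{sec:coin}.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and $U\sd W$ for the symmetric difference of two sets.
A \emph{sign} is an element of $\{-1,1\}$. For real $x$, let $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$,
and let $\clip(x)$ be the point of $[-1,1]$ nearest to $x$.
The security parameter is $\kappa$. The number of parties $n$ and the round parameter $r$ are polynomially bounded functions of $\kappa$.

\section{Coin-flipping background}\label{sec:coin}

The parties communicate in synchronous rounds, over a broadcast channel and private channels, with no trusted setup.
An adversary is a non-uniform probabilistic polynomial-time algorithm that chooses whom to corrupt before the protocol starts.
It is \emph{rushing}: in each round it receives the honest parties' messages before sending its own.
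It is \emph{fail-stop} if the corrupted parties follow the protocol, except that some of them may fall silent.

\begin{definition}[Fair coin flipping]\label{def:fair}
In a \emph{coin-flipping protocol} the parties have no inputs and each outputs a sign.
When all are honest, they output a common sign whose expectation is negligible.
The protocol is \emph{$(\beta,\eps)$-fair} if, for every adversary that leaves at least $\beta n$ parties honest,
the honest parties output a common sign $\out$ except with negligible probability, and $|\E[\out]|$ is at most $\eps$ plus a negligible function.
\end{definition}

We call $|\E[\out]|$ the \emph{bias}. It is twice the statistical distance of $\out$ from uniform.

\begin{definition}[Fairness exponent]\label{def:exponent}
For $0<\beta<1/2$, let $\alpha(\beta)$ be the supremum of all $a$ such that, for all $r$ and all $n\le r$,
there is an $n$-party protocol with $O(r)$ rounds that is $(\beta,O(r^{-a}))$-fair. The hidden constants may depend only on $\beta$ and $a$.
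\end{definition}

\section{Cryptographic background}\label{sec:crypto}

Our protocol assumes enhanced trapdoor permutations and collision-resistant hash functions, and uses them only through the results in this section.

\subsection{Secure multi-party computation}

In the ideal model \emph{with identifiable abort}, the adversary first receives the outputs of the corrupted parties.
It then either lets all honest parties receive their outputs, or names a corrupted party, whose identity all honest parties receive instead.
In the ideal model with \emph{full security}, the adversary chooses the corrupted parties' inputs, and then everyone receives output.

\begin{theorem}[\cite{GMW87,Pas04}; see also \cite{CHOR22,CRSW22}]\label{thm:idabort}
Under the above assumptions, every efficient functionality can be computed with identifiable abort in a constant number of rounds,
against any number of corruptions.
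\end{theorem}

\begin{theorem}[\cite{BMR90}]\label{thm:full}
Under the above assumptions, every efficient functionality can be computed with full security in a constant number of rounds,
if a strict majority of the parties is honest.
\end{theorem}

Replacing polynomially many sequential calls to these protocols by their ideal versions changes the distribution of the output negligibly \cite{Can00}.

\subsection{Secret sharing and signatures}

A string is \emph{XOR-shared} among a nonempty set if the members hold uniform strings subject to their XOR being the secret.
In Shamir's \emph{$(t+1)$-out-of-$m$} scheme \cite{Sha79}, any $t+1$ shares determine the secret.
Any $t$ shares are uniform and independent of the secret, and together with the secret they determine the other shares.
We also use an existentially unforgeable signature scheme, which exists if one-way functions do \cite{Rom90}.

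\section{Blinded walks}\label{sec:blinded}

Throughout this section, fix integers $h<t<2h$, and put $m=h+t$ and $q=h/t$.
We call the elements of $[m]$ \emph{seats}. A set $C$ of $t$ seats is corrupted and the other $h$ seats are honest.
A \emph{survivor set} is a set $V$ with $[m]\setminus C\subseteq V\subseteq[m]$ and $|V|\le t$.

\subsection{Correlated pads}

\begin{definition}[Pad]
For $0<\rho<1$, a \emph{$\rho$-pad} is a centered Gaussian vector $(N_U)_{U\subseteq[m]}$ with $\E[N_UN_W]=\rho^{|U\sd W|}$.
\end{definition}

The covariance matrix is the $m$-th tensor power of $\left(\begin{smallmatrix}1&\rho\\\rho&1\end{smallmatrix}\right)$, so it is positive definite.

A \emph{design} consists of the family $\cU$ of sets that receive backups and, for each survivor set $V$,
the subfamily $\cU_V$ of backups that the survivors use. We consider two designs, each with two associated numbers $\mu$ and $\nu$.
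\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|l|c|c}
Design & $\cU$ & $\cU_V$ & $\mu$ & $\nu$\\\hline
A & all $h$-subsets of $[m]$ & all $h$-subsets of $V$ & $q$ & $1-q$\\
B & all subsets of $[m]$ & $\{V\}$ & $1$ & $1/(4q)$
\end{tabular}
\end{center}
Let $\cU[C]=\{U\in\cU:U\subseteq C\}$; these are the backups that the adversary can read.
For a vector $x$ indexed by sets, let $x[V]$ be the average of $x_U$ over $U\in\cU_V$.

The first lemma says that the survivors' pad is nearly unpredictable.

\begin{lemma}\label{lem:leak}
Let $N$ be a $\rho$-pad. In either design, every survivor set $V$ satisfies
\[
\bigl|\E\bigl[N[V]\bigm|(N_W)_{W\subseteq C}\bigr]\bigr|\ \le\ \rho^{\rho\mu h}\max_{W\subseteq C}|N_W| .
\]
\end{lemma}

\begin{proof}
If $W\subseteq C$ then $|U\sd W|=|U\setminus C|+|(U\cap C)\sd W|$.
So $N_U-\rho^{|U\setminus C|}N_{U\cap C}$ is uncorrelated with every such $N_W$, and hence independent of them jointly.
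The conditional expectation of $N_U$ is therefore $\rho^{|U\setminus C|}N_{U\cap C}$.
It remains to bound the average of $\rho^{|U\setminus C|}$ over $U\in\cU_V$.

In Design B this average is $\rho^h$. In Design A, give weight $\rho$ to the seats of $V\setminus C$ and weight $1$ to the other seats of $V$.
The mean weight is at most $1-q(1-\rho)$, since $h/|V|\ge q$. By Maclaurin's inequality, the average product of $h$ distinct weights
is at most the $h$-th power of the mean weight. In both designs we get the bound
$(1-\mu(1-\rho))^h\le e^{-\mu h(1-\rho)}\le\rho^{\rho\mu h}$, where the last step uses $1-\rho\ge\rho\ln(1/\rho)$.
\end{proof}

The second lemma says that the adversary's own pads hide a small common shift.
Let $\bar N$ be the average of $N_U$ over $U\in\cU[C]$, and let $\Lambda$ be its variance.
Then $G(N)=\bar N/\sqrt\Lambda$ is a standard Gaussian.

\begin{lemma}\label{lem:hide}
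Let $N$ be a $\rho$-pad, let $s$ be an independent uniform sign, and let $c>0$. In either design,
\[
\bigl|\E\bigl[s\bigm|(cs+N_U)_{U\in\cU[C]}\bigr]\bigr|\ \le\ c\,\rho^{-\nu h}\,(1+|G(N)|).
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the covariance matrix of $(N_U)_{U\in\cU[C]}$. Its rows all have the same sum.
In Design A this holds by symmetry under permutations of $C$, and in Design B each row sums to $(1+\rho)^t$.
As $\Lambda$ is the mean entry of $\Sigma$, the all-ones vector satisfies $\Sigma\mathbf 1=|\cU[C]|\,\Lambda\,\mathbf 1$.

Let $o$ be the observed vector. The log-likelihood ratio of $s=1$ against $s=-1$ is
$2c\,\mathbf 1^{\top}\Sigma^{-1}o=2c(cs+\bar N)/\Lambda$.
With $\lambda=c/\sqrt\Lambda$, the posterior mean of $s$ is therefore $\tanh(\lambda^2s+\lambda G(N))$.
Its absolute value is at most $\min\{1,\lambda^2+\lambda|G(N)|\}\le\lambda(1+|G(N)|)$.

Finally, let $U$ and $W$ be independent and uniform in $\cU[C]$. The expectation of $|U\sd W|$ is $2tq(1-q)$ in Design A and $t/2$ in Design B.
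Both equal $2\nu h$. By Jensen's inequality, $\Lambda=\E[\rho^{|U\sd W|}]\ge\rho^{2\nu h}$.
\end{proof}

\subsection{Blinding a random walk}

We now apply the pads to a martingale that starts at $0$ and ends close to a sign.
Both the steps and the pads shrink near $\pm1$, so that the blinded values can serve as means of coins.
Fix a design and $r\ge200$, and set
\[
\theta=\frac{\mu}{\mu+\nu},\qquad \rho=r^{-1/((\mu+\nu)h)},\qquad \Delta=\sqrt{\frac{8\ln r}{r}}\le\frac12,\qquad L=\sqrt{2(m+4\ln r)} .
\]

\begin{definition}[Blinded walk]\label{def:walk}
Sample uniform signs $s_1,\dots,s_r$ and $\rho$-pads $N^1,\dots,N^r$, all independent. Let $v_0=0$ and $y^0_U=0$. For $i\in[r]$ and $U\in\cU$, let
\[
g_{i-1}=1-|v_{i-1}|,\qquad v_i=v_{i-1}+g_{i-1}\Delta s_i,\qquad y^i_U=v_i+\frac{g_{i-1}}{2L}\,N^i_U .
\]
The \emph{outcome} $X$ is a random sign of mean $v_r$, and the values $y^i_U$ are the \emph{backups}.
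\end{definition}

Note that $0<g_i\le1$ for all $i$, where $g_r=1-|v_r|$, and that $\E[X]=0$.

\begin{definition}[Abort game]\label{def:game}
A blinded walk is sampled. In round $i\in[r]$ a computationally unbounded attacker is shown $(y^i_U)_{U\in\cU[C]}$, and in round $r+1$ it is shown $X$.
After seeing the values of a round, it may abort by naming a survivor set $V$.
If it aborts in round $i$, the result is a fresh sign of mean $\clip(y^{i-1}[V])$. If it never aborts, the result is $X$.
\end{definition}

\begin{lemma}\label{lem:game}
For every attacker, the result $\out$ of the abort game satisfies
\[
|\E[\out]|\ \le\ r^{-\rho\theta}+48L^2(\ln r)\,r^{-\theta}+3/r .
\]
\end{lemma}

\begin{proof}
Let $M$ be the largest absolute value among the standard Gaussians $N^i_U$ and $G(N^i)$, over $i\in[r]$ and $U\subseteq[m]$.
The Gaussian tail bound gives $\E[(M-L)^+]\le r(2^m+1)e^{-L^2/2}\le1/r$. In particular $\E[M]\le2L$.

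We give the attacker extra information. Let $\cF_i$ be generated by its coins, by $s_j$ and $(N^j_W)_{W\subseteq C}$ for all $j<i$,
and by the values shown in round $i$. The event $A_i$ that it aborts in round $i$, and the set $V$ that it then names, are $\cF_i$-measurable.
The events $A_i$ are disjoint. Since $\E[X]=0$,
\[
\E[\out]=\sum_{i=1}^{r+1}\E\Bigl[\mathbf 1_{A_i}\Bigl(\bigl(\clip(y^{i-1}[V])-y^{i-1}[V]\bigr)+\bigl(y^{i-1}[V]-v_{i-1}\bigr)+\bigl(v_{i-1}-X\bigr)\Bigr)\Bigr].
\]
We bound the contributions of the three differences in turn.

\emph{Clipping.} For $i\in[r]$ we have $|y^i_U|\le|v_{i-1}|+g_{i-1}(1/2+M/(2L))\le1+(M-L)^+$. So the first difference contributes at most $1/r$.

\emph{The survivors' pad.} The second difference is zero for $i=1$. For $i\ge2$ it equals $g_{i-2}N^{i-1}[V]/(2L)$.
Now $\cF_i$ is generated by $(N^{i-1}_W)_{W\subseteq C}$ and by variables independent of $N^{i-1}$.
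By Lemma~\ref{lem:leak}, the conditional expectation of this difference given $\cF_i$ is at most $\rho^{\rho\mu h}M/(2L)$ in absolute value.
The total contribution is at most $\rho^{\rho\mu h}=r^{-\rho\theta}$.

\emph{The current step.} Let $i\le r$. Given $s_1,\dots,s_i$, the pads and the attacker's coins, $X$ has mean $v_i$.
Hence $\E[X-v_{i-1}\mid\cF_i]=g_{i-1}\Delta\,\E[s_i\mid\cF_i]$.
The attacker's information from before round $i$ determines $v_{i-1}$ and is independent of $(s_i,N^i)$.
Given that information, the values shown in round $i$ are equivalent to $(2L\Delta s_i+N^i_U)_{U\in\cU[C]}$.
By Lemma~\ref{lem:hide}, rounds $1,\dots,r$ together contribute at most
\[
\Delta\cdot2L\Delta\cdot\rho^{-\nu h}\,(1+\E[M])\ \le\ 6L^2\Delta^2r^{1-\theta}\ =\ 48L^2(\ln r)\,r^{-\theta}.
\]
Round $r+1$ contributes at most $\E|X-v_r|=\E[1-v_r^2]\le2\E[g_r]$.
To bound this, let $\sigma$ be the sign of $v_{i-1}$ (either sign if $v_{i-1}=0$). Then $g_i\le1-\sigma v_i=g_{i-1}(1-\sigma\Delta s_i)$.
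Since $\frac12(\sqrt{1+\Delta}+\sqrt{1-\Delta})\le1-\Delta^2/8$, we obtain
$\E[g_r]\le\E[\sqrt{g_r}]\le e^{-r\Delta^2/8}=1/r$.
\end{proof}

\section{Our protocol}\label{sec:protocol}

\subsection{Dealing the backups}

The parties sample a blinded walk by secure computation, and hand its backups to a committee of $m=O(\log r)$ seats.
A party may hold several seats, and acts separately for each. The backups of round $i$ stay masked until a key $K_i$ is reconstructed in public.

\begin{framed}
\begin{center}
\textbf{Functionality $\Setup_P$.} Run by a set $P$ of parties, with no inputs.
\end{center}
\begin{enumerate}
\item Assign each seat in $[m]$ to an independent, uniformly random member of $P$.
\item Sample a blinded walk. XOR-share each $y^i_U$, for $i\in[r]$ and nonempty $U\in\cU$, among the seats in $U$.
Let $d_{i,j}$ be the concatenation of the shares of seat $j$ for round $i$.
\item Choose uniform strings $k_{i,j}$ and let $c_{i,j}=d_{i,j}\oplus k_{i,j}$. Let $K_i=(k_{i,j})_{j\in[m]}$ for $i\in[r]$, and let $K_{r+1}=X$.
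\item Split each $K_i$ into $(t+1)$-out-of-$m$ shares $e_{i,1},\dots,e_{i,m}$.
\item Generate a signing key, and sign every $c_{i,j}$ and $e_{i,j}$ together with its type and indices.
Output the seat assignment and the verification key to everyone, and the signed values with index $j$ to the holder of seat $j$.
\end{enumerate}
\end{framed}

\begin{remark}
The functionality rounds each backup to $\kappa$ binary places. With polynomially many bits of working precision,
the rounded walk can be sampled up to negligible statistical distance.
A rounded view is a function of the exact view, and rounding moves the mean of the result by at most $2^{-\kappa}$.
So Lemma~\ref{lem:game} still applies, up to a negligible term.
\end{remark}

\subsection{Protocol for fewer than two thirds corruptions}

\begin{framed}
\begin{center}
\textbf{Protocol 1.} Coin flipping with blinded backups.
\end{center}
\begin{enumerate}
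\item Let $P=[n]$. The parties in $P$ compute $\Setup_P$ with identifiable abort. If a cheater is identified, they remove it from $P$ and try again.
\item For $i=1,\dots,r+1$, every seat $j$ broadcasts its signed share $e_{i,j}$. Let $S$ be the set of seats whose message is validly signed.
If $|S|\le t$, go to Step 3. Otherwise everyone reconstructs $K_i$ from the first $t+1$ valid shares. On reconstructing $K_{r+1}=X$, everyone outputs $X$ and halts.
\item The seats in $S$ compute the following with full security. Seat $j$ inputs its signed $c_{i-1,j}$.
Let $V\subseteq S$ be the set of seats with valid inputs. Using the public $K_{i-1}$, recover $y^{i-1}[V]$,
and return a random sign of mean $\clip(y^{i-1}[V])$. (If $i=1$, return a uniform sign; if $i>1$ and $|V|<h$, return $1$.)
The seats in $S$ broadcast the result, and every party outputs the sign broadcast most often, with ties resolved to $1$.
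\end{enumerate}
\end{framed}

To block a round, the adversary has to silence so many of its own seats that the survivors have an honest majority.
It can therefore abort only once, as in the abort game.

\begin{theorem}\label{thm:upper}
Assume that enhanced trapdoor permutations and collision-resistant hash functions exist. Let $1/3<\beta<1/2$ and $\eta>0$ be constants, and let
\[
a(\beta)=\max\Bigl\{\frac{\beta}{1-\beta},\ \frac{4\beta}{1+3\beta}\Bigr\}.
\]
For all $r$ and all $n\le r$ there is an $n$-party coin-flipping protocol with $O(r)$ rounds that is $(\beta,O(r^{-a(\beta)+\eta}))$-fair.
The hidden constants depend only on $\beta$ and $\eta$.
\end{theorem}

\begin{proof}
We may assume that $r\ge200$. Choose a rational $\beta'\in(1/3,\beta)$ with $a(\beta')\ge a(\beta)-\eta/2$, and let $c_0=\max\{(\beta-\beta')^{-2},6/\eta\}$.
Let $m$ be the least integer such that $m\ge c_0\ln r$ and $h=\beta'm$ is an integer, and let $t=m-h$. Then $h<t<2h$ and $m=O(\log r)$.
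Design A has $\theta=q=\beta'/(1-\beta')$, and Design B has $\theta=4q/(4q+1)=4\beta'/(1+3\beta')$.
We run Protocol 1 with the better design, so $\theta=a(\beta')$.

Since $2^m$ is polynomial in $r$, all functionalities are efficient. Step 1 makes at most $n\le r$ attempts, so by
Theorems~\ref{thm:idabort} and~\ref{thm:full} the protocol has $O(r)$ rounds. An honest execution outputs $X$.
After Step 1 the honest parties agree on the seats and the verification key. Their output is a function of these and of the broadcast messages,
so they agree on it as well.

It remains to bound the bias. Call an attempt in Step 1 \emph{good} if at least $h$ seats go to honest parties.
Only corrupted parties are ever removed from $P$, so each seat is honest with probability at least $\beta$.
By Hoeffding's inequality, an attempt fails to be good with probability at most $e^{-2(\beta-\beta')^2m}\le r^{-2}$.
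So all attempts are good except with probability $1/r$.

If the final attempt is good and Step 3 is reached, then $S$ contains at least $h>t/2\ge|S|/2$ honest seats.
So Theorem~\ref{thm:full} applies, and the sign broadcast most often is the true result.
Up to negligible error we may therefore treat the secure computations as ideal, and assume that no signature is forged.

We now turn the adversary into an attacker in the abort game. In a good attempt the corrupted seats receive masked strings,
at most $t$ shares of each $K_i$, and signatures on these. All of this is independent of the walk.
The attacker can thus simulate Step 1 on its own, using uniform strings and its own signing key. It gives up if some attempt is not good.
Otherwise it fixes a set $C$ of exactly $t$ seats containing the corrupted ones, samples uniform $c_{i,j}$ and $e_{i,j}$ also for the honest seats in $C$,
and enters the game.

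In round $i\le r$ the attacker is shown $y^i_U$ for $U\in\cU[C]$. It samples shares $d_{i,j}$ for $j\in C$,
uniformly subject to being consistent with these values. It sets $k_{i,j}=c_{i,j}\oplus d_{i,j}$ for $j\in C$, and picks $k_{i,j}$ uniformly for $j\notin C$.
This determines $K_i$, and hence the shares $e_{i,j}$ of the remaining seats. The attacker signs the honest seats' shares and passes them to the adversary.
Round $r+1$ is simulated in the same way from $X$. The simulation is exact, because the adversary never sees $c_{i,j}$ for $j\notin C$,
and a proper subset of XOR-shares is uniform.

If $|S|\le t$ in some round, the attacker reads the set $V$ off the inputs to the ideal computation in Step 3 (taking $V=S$ if $i=1$).
This set contains all honest seats and has size at most $t$, so it is a survivor set. The attacker aborts with $V$.
The result of the game then has the same distribution as the output of the protocol.

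By Lemma~\ref{lem:game}, the bias is $O(r^{-\rho\theta}+r^{-\theta}\log^2r+1/r)$, plus a negligible term.
Both designs have $\mu+\nu\ge1$, so $\rho\ge r^{-1/h}\ge e^{-3/c_0}\ge1-\eta/2$.
Hence $\rho\theta\ge\theta-\eta/2\ge a(\beta)-\eta$, and the theorem follows.
\end{proof}

\subsection{Remarks on efficiency}

The committee holds up to $r2^m$ backups, so the communication is polynomial, but its degree grows as $\eta$ shrinks.
The condition $n\le r$ is used only to limit the number of attempts in Step 1.
For $n=O(\log\log r)$ the bounds of \cite{BOO15} can be better than ours.

\section{Limits of blinding}\label{sec:lower}

We now show that when $\beta$ is small, no way of hiding the backups does much better than the majority protocol.
An adversary would gain order $1/\sqrt r$ if it could make the honest parties output one of \emph{its own} backups, which it cannot do.
However, this impossible attack belongs to a polynomial family of attacks, and nearby members of the family are possible.

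Throughout this section, fix an $n$-party, $r$-round protocol that is $(\beta,\eps)$-fair, where $\beta$ may depend on $\kappa$ and
\begin{equation}\label{eq:range}
0<\beta\le1/100,\qquad \beta n\ge60\ln(1000r).
\end{equation}
Put $\delta=1/(1000r)$ and $B=\sqrt{8r}$. All our attacks are fail-stop, and their size is bounded by one polynomial.
As adversaries are non-uniform, a single negligible function bounds the error terms of Definition~\ref{def:fair} for all of them.
We absorb these terms, and the errors due to finite precision, into $\eps$.

\subsection{What a coalition can observe}

We use party $n$ as a reference, and let all sets below be subsets of $[n-1]$.
For a set $W$ and $0\le i\le r$, let $Z^i_W$ be the output of party $n$ when everyone follows the protocol for $i$ rounds,
and the parties outside $W\cup\{n\}$ then fall silent. These are functions of the parties' random tapes.
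For every $W$, the value $Z^r_W$ is the output $Z$ of the honest execution.
A rushing adversary that controls $W\cup\{n\}$ can compute $Z^i_W$ before sending its messages of round $i$, by simulating the rest of that execution.

Choose a uniformly random set $U$, and then $k=800r$ independent, uniformly random subsets $W_1,\dots,W_k$ of $U$.
These choices are independent of the tapes. Define
\[
a_i=\frac1k\sum_{j=1}^kZ^i_{W_j},\qquad D_i=a_i-a_{i-1},\qquad
w_i=\begin{cases}D_i&\text{if }\sum_{j<i}D_j^2<4,\\0&\text{otherwise,}\end{cases}
\]
where $a_i$ is defined for $0\le i\le r$, and $D_i$ and $w_i$ for $i\in[r]$.
An adversary that controls $U\cup\{n\}$ knows $w_i$ before it speaks in round $i$.

\begin{lemma}\label{lem:path}
In every execution, $\sum_iw_i^2\le8$, $\ \sum_i|w_i|\le B$, and
\[
\sum_{i=1}^rw_i\,(Z-a_{i-1})\ \ge\ \tfrac12(Z-a_0)^2 .
\]
\end{lemma}

\begin{proof}
The first bound holds because $|D_i|\le2$, and the second follows by Cauchy--Schwarz.
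Let $\tau\le r$ be the last index with $\sum_{j<\tau}D_j^2<4$.
Summing the identity $2D_i(Z-a_{i-1})=(Z-a_{i-1})^2-(Z-a_i)^2+D_i^2$ over $i\le\tau$ gives
\[
2\sum_{i=1}^rw_i(Z-a_{i-1})=(Z-a_0)^2-(Z-a_\tau)^2+\sum_{i\le\tau}D_i^2 .
\]
If $\tau=r$ then $a_\tau=Z$. Otherwise $\sum_{i\le\tau}D_i^2\ge4\ge(Z-a_\tau)^2$.
\end{proof}

\subsection{A polynomial family of attacks}

For $z\in[-1,1]$, sample a set $V$ given $U$ as follows. Independently for each party in $[n-1]$,
include it with probability $(1+z)/4$ if it is in $U$, and with probability $(1-z)/4$ if it is not.
For a real function $F$ on sets, let $(T_zF)(U)=\E[F(V)\mid U]$. This is a polynomial in $z$, and we use it to define $T_z$ for all complex $z$. Let
\[
f(z)=\E\Bigl[\sum_{i=1}^rw_i\cdot(T_zF_i)(U)\Bigr],\qquad\text{where }F_i(V)=Z-Z^{i-1}_V .
\]
Then $f$ is a polynomial too. We bound it on a disc, on an interval, and at the point $1$.

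\begin{lemma}\label{lem:disc}
For all complex $z$ with $|z|\le\sqrt3$, we have $|f(z)|\le2B$.
\end{lemma}

\begin{proof}
Let $\phi_j(V)=(4\cdot\mathbf 1[j\in V]-1)/\sqrt3$. The products $\phi_S=\prod_{j\in S}\phi_j$ form an orthonormal basis
under the product measure that includes each party with probability $1/4$.
Let $\chi_j(U)$ be $1$ if $j\in U$ and $-1$ otherwise. The products $\chi_S$ are orthonormal under the uniform measure.
We have $\E[\phi_j(V)\mid U]=z\chi_j(U)/\sqrt3$, and so $T_z\phi_S=(z/\sqrt3)^{|S|}\chi_S$.
For $|z|\le\sqrt3$, Parseval's identity now gives $\E_U|(T_zF)(U)|^2\le\max_VF(V)^2$.

The functions $F_i$ are bounded by $2$, and depend only on the tapes, which are independent of $U$.
By Cauchy--Schwarz and Lemma~\ref{lem:path}, $|f(z)|\le\sqrt8\cdot\sqrt{4r}=2B$.
\end{proof}

\begin{lemma}\label{lem:interval}
For all real $z$ with $|z|\le1-10\beta$, we have $|f(z)|\le2B(\eps+\delta)$.
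\end{lemma}

\begin{proof}
For such $z$ we have $f(z)=\E[\sum_iw_i(Z-Z^{i-1}_V)]$.
The size of $V\setminus U$ is binomial, with mean $(n-1)(1-z)/8\ge1.25\beta(n-1)\ge1.2\beta n$.
By the Chernoff bound and \eqref{eq:range}, it is less than $\beta n$ with probability at most $e^{-\beta n/60}\le\delta$.
This event contributes at most $2B\delta$.

Now fix $U$, $W_1,\dots,W_k$ and $V$ with $|V\setminus U|\ge\beta n$. Consider the adversary that corrupts everyone outside $V\setminus U$ and plays honestly,
except that it may \emph{stop} once. It draws a uniform number in $[0,1]$, and stops in the first round $i$ in which $\sum_{j\le i}w_j^+/B$ exceeds that number.
Given the tapes, it stops in round $i$ with probability $w_i^+/B$.
To stop in round $i$ means to silence all parties outside $V\cup\{n\}$ from round $i$ on.

If it stops in round $i$, the honest parties output $Z^{i-1}_V$. Indeed, the same execution is produced by an adversary that corrupts only
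the parties outside $V\cup\{n\}$, so the honest parties agree with party $n$. If it never stops, they output $Z$.
The expected output is thus $\E[Z]-\E[\sum_iw_i^+(Z-Z^{i-1}_V)]/B$.
Since $\E[Z]$ is negligible, fairness gives $|\E[\sum_iw_i^+(Z-Z^{i-1}_V)]|\le\eps B$.
The same argument applies to $w_i^-$, and $w_i=w_i^+-w_i^-$.
\end{proof}

\begin{lemma}\label{lem:point}
We have $f(1)\ge0.4-4(\eps+\delta)$.
\end{lemma}

\begin{proof}
At $z=1$, the set $V$ is a uniform subset of $U$. So $f(1)=\E[\sum_iw_i(Z-\bar a_{i-1})]$, where $\bar a_i$ is the average of $Z^i_W$ over all $W\subseteq U$.
Given $U$ and the tapes, $a_i$ is the mean of $k$ independent signs with expectation $\bar a_i$. Hence $\E[(a_i-\bar a_i)^2]\le1/k$.
By Lemma~\ref{lem:path} and Cauchy--Schwarz,
\[
f(1)\ \ge\ \tfrac12\E[(Z-a_0)^2]-\sqrt{8r/k}\ \ge\ 0.4-\E[a_0Z].
\]

It remains to show that $\E[a_0Z]\le4\eps+\delta$. The set $H=[n-1]\setminus U$ contains the set $V\setminus U$ of the previous proof,
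so $|H|\ge\beta n$ except with probability $\delta$. Fix such a $U$, and $W_1,\dots,W_k$, and corrupt everyone outside $H$.
Let $Y$ be the honest output when all corrupted parties are silent from the start. Then $|\E[Y]|\le\eps$.
Moreover, $Y$ depends only on the tapes of $H$, while $a_0$ depends only on those of $U\cup\{n\}$, so they are independent.

Consider the adversary that is silent from the start with probability $(1-a_0)/2$, and otherwise plays honestly. The expected output is
\[
\tfrac12\E[(1+a_0)Z]+\tfrac12(1-\E[a_0])\E[Y]\ \ge\ \tfrac12\E[a_0Z]-\eps .
\]
By fairness this is at most $\eps$, so $\E[a_0Z]\le4\eps$ for this choice of sets.
\end{proof}

\subsection{The lower bound}

A polynomial that is bounded on the disc and small on the interval cannot be large just beyond the end of the interval.
We use Hadamard's three-circles theorem in the following form. Let $\Phi$ be holomorphic on a neighborhood of the annulus $1\le|\zeta|\le3$,
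with $|\Phi|\le M_1$ on the inner circle and $|\Phi|\le M_3$ on the outer circle. Then $|\Phi(3^u)|\le M_1^{1-u}M_3^{u}$ for all $u\in[0,1]$.

\begin{theorem}\label{thm:lower}
Let $0<\beta\le1/100$ and $\beta n\ge60\ln(1000r)$. If an $n$-party, $r$-round coin-flipping protocol is $(\beta,\eps)$-fair,
even just against fail-stop adversaries, then for all sufficiently large $\kappa$,
\[
\eps\ \ge\ 10^{-3}\,r^{-1/(2-9\sqrt\beta)} .
\]
\end{theorem}

\begin{proof}
We may assume that $\eps+\delta\le1/40$, since otherwise the bound holds already. Then $f(1)\ge0.3$ by Lemma~\ref{lem:point}.

Let $\ell=1-10\beta\ge0.9$, and let $\Phi(\zeta)=f\bigl(\ell(\zeta+\zeta^{-1})/2\bigr)$.
If $|\zeta|=1$, the argument of $f$ lies in $[-\ell,\ell]$. If $|\zeta|=3$, its modulus is at most $5/3<\sqrt3$.
By Lemmas~\ref{lem:interval} and~\ref{lem:disc}, we can take $M_1=2B(\eps+\delta)$ and $M_3=2B$.

We have $f(1)=\Phi(3^u)$, where $u\ge0$ solves $\cosh(u\ln3)=1/\ell$. Since $\cosh x\ge1+x^2/2$,
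\[
u\ \le\ \frac{\sqrt{20\beta/\ell}}{\ln3}\ \le\ s,\qquad\text{where }s=4.5\sqrt\beta\le0.45 .
\]
The three-circles theorem gives $0.3\le2\sqrt{8r}\,(\eps+\delta)^{1-s}$. As $s<1/2$, it follows that
\[
\eps+\delta\ \ge\ (19\sqrt r)^{-1/(1-s)}\ \ge\ \frac1{361}\,r^{-1/(2-2s)} .
\]
Also $\delta\le10^{-3}r^{-1/(2-2s)}$, so $\eps\ge0.0017\,r^{-1/(2-2s)}$.
Since $r$ is polynomially bounded, the difference between $0.0017$ and $0.001$ covers the negligible terms that were absorbed into $\eps$.
\end{proof}

The attacks use the protocol as a black box, and simulate it $O(r^2)$ times, whatever the value of $\beta$.

\begin{corollary}\label{cor:sqrt}
Let $\ln r\ge10$ and $n\ge60\ln^2r\cdot\ln(1000r)$. Every $n$-party, $r$-round coin-flipping protocol that is $(1/\ln^2r,\eps)$-fair has $\eps=\Omega(1/\sqrt r)$.
\end{corollary}

\begin{proof}
For $\beta\le1/100$ we have $1/(2-9\sqrt\beta)\le1/2+5\sqrt\beta$. Apply Theorem~\ref{thm:lower} with $\beta=1/\ln^2r$, for which $r^{-5\sqrt\beta}=e^{-5}$.
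\end{proof}

\begin{corollary}
Under the assumptions of Theorem~\ref{thm:upper}, $\alpha(\beta)\to1$ as $\beta\to1/2$, and $\alpha(\beta)\to1/2$ as $\beta\to0$.
\end{corollary}

\begin{proof}
The first limit follows from Theorem~\ref{thm:upper} and the bound $\alpha(\beta)\le1$ of \cite{Cle86}.
The second follows from Theorem~\ref{thm:lower} with $n=r$, and the bound $\alpha(\beta)\ge1/2$ of \cite{BOO15,CHOR22}.
\end{proof}

\section{Conclusion}

Parties who blind their own backups can flip a coin more fairly than the majority protocol does, with a bias that does not grow with their number,
provided that more than a third of them are honest. When the honest fraction is small, every method of blinding leaks,
and the majority protocol is close to optimal.

The exact exponent remains open. In particular, we do not know whether $\alpha(\beta)=1$ for some $\beta<1/2$,
or whether $\alpha(\beta)=1/2$ for some $\beta>0$. Our protocol stops at $\beta=1/3$ because its survivors need an honest majority.
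A natural next step is to let the survivors run a blinded protocol of their own.

\end{document}
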